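\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{corollary*}{Corollary}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\red}{\lfloor\Delta\rfloor}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Deformation invariance of the dual complex]{Deformation
invariance of the dual complex of log canonical singularities and
Calabi--Yau degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Construction}
All varieties are complex and quasi-projective. By a \emph{pair}
$(Y,\Delta)$ we mean a normal variety with a $\Q$-divisor, not
necessarily effective, such that $K_Y+\Delta$ is $\Q$-Cartier and all
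log discrepancies are nonnegative. Divisors over $Y$ of log
discrepancy $0$ are called \emph{places}, and their images are called
\emph{centers}. Take a log resolution and pull $\Delta$ back
crepantly. The dual complex of the sum of the components with
coefficient $1$ is \emph{the dual complex} $\Gamma=\Gamma(Y,\Delta)$
\emph{of the pair}. We put $\dim\varnothing=-1$ and write $\cong$ for
a piecewise linear (PL) homeomorphism.

The cone over $\Gamma$ is the set $\V$ of quasi-monomial valuations
of log discrepancy $0$ centered on $Y$. This set and its rational PL
structure do not depend on the resolution (see \cite{dFKX},
\cite{JM}). The rational points of $\Gamma$ are the places. For
$f\in\C(Y)^*$ the function $v\mapsto v(f)$ is rational PL. We identify
$\Gamma$ with the slice $\{\rho=1\}$ of $\V$ for any convenient
positive homogeneous rational PL function $\rho$. The link of a place
$E$ in $\Gamma$ is $\Gamma(E,\Delta_E)$, where $\Delta_E$ is given by
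adjunction. If $\ord_Ef=0$, then near $E$ the function $v(f)$ is the
cone over the function defined by $f|_E$ on the link. Both facts can be
read off a log resolution of $\Delta$ and $\dv f$ on which $E$ appears.

If $X$ has an isolated log canonical (lc) singularity which is not
klt, then $\Gamma(X)=\Gamma(X,0)$ is its \emph{minimal dual complex}.
Stepanov \cite{Stepanov} proved that the dual complex of a resolution
has a well defined homotopy type, and de Fernex, Koll\'ar and Xu
\cite{dFKX} showed that $\Gamma(X)$ represents it. If $X$ is a minimal
model of a degeneration of Calabi--Yau manifolds with reduced special
fiber $X_0$, then $\Gamma(X,X_0)$ is the \emph{essential skeleton} of
Kontsevich and Soibelman (see \cite{KS}, \cite{NX}). It is a deformation
retract of the Berkovich space of the generic fiber and the expected
base of the SYZ fibration.

In a family, these complexes are constant over a dense open subset of
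the base, where a simultaneous resolution exists. At special points
Hodge theory gives information on their rational homology only. We
show that at such points the whole PL type is preserved, provided that
the dimension is.

\section{PL type of the dual complex is a deformation invariant}
In the following statements $C$ is a smooth connected curve.

\begin{theorem}\label{T:sing}
Let $X\to C$ be a flat family with $K_X$ $\Q$-Cartier, and let
$c\mapsto x_c$ be a section. Suppose that every fiber $X_c$ is normal,
lc, and klt outside $x_c$. If $\dim\Gamma(X_c)$ does not depend on
$c$, then all the complexes $\Gamma(X_c)$ are PL homeomorphic.
\end{theorem}

\begin{theorem}\label{T:smoothing}
Let $Y\to S$ be a flat family over a smooth variety with $K_Y$
$\Q$-Cartier, whose fiber $X_0$ over $p\in S$ is connected and
semi-log canonical. For a smooth curve germ $\gamma\colon(C,0)\to(S,p)$
let $Y_\gamma$ be the pullback of $Y$, considered near $X_0$. Then the
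complexes $\Gamma(Y_\gamma,X_0)$ are PL homeomorphic for all $\gamma$
such that $Y_\gamma\setminus X_0$ is klt.
\end{theorem}

\begin{theorem}\label{T:pairs}
Let $(X,D+B)\to C$ be a flat projective family with connected fibers,
where $D$ is a reduced $\Q$-Cartier divisor, $B\ge0$, and
$K_X+D+B\sim_{\Q,C}0$. Suppose that every $(X_c,B_c)$ is klt and every
$(X_c,D_c+B_c)$ is lc. If $\dim\Gamma(X_c,D_c+B_c)$ does not depend on
$c$, then all these complexes are PL homeomorphic.
\end{theorem}

Next, let $B$ be a simple normal crossing divisor on a smooth variety
$S$. Consider a smooth projective family over $S\setminus B$ whose fibers
are connected and have trivial canonical bundle. An \emph{arc} at
$p\in S$ is a smooth curve germ $\gamma\colon(C,0)\to(S,p)$ not contained
in $B$. Let $\Sk(\gamma)$ be the essential skeleton of the induced
degeneration, taken after a sufficiently divisible base change.

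\begin{theorem}\label{T:skeleton}
The PL type of $\Sk(\gamma)$ depends only on the point $p=\gamma(0)$.
It is constant on every connected subset of $S$ on which its dimension
is constant. In particular, all the arcs ending on one connected
component of the locus of maximal degenerations have the same skeleton.
\end{theorem}

The proofs are based on a Morse theory for the functions $v(f)$. Its
inductive step needs the following relative notion. A
\emph{CY fibration} is a pair $(Y,\Delta)$ with a projective contraction
$\pi\colon Y\to S$ such that $K_Y+\Delta\sim_{\Q,S}0$ and $\Delta$ is
effective on the generic fiber. It is \emph{effective} if $\Delta\ge0$.
Nothing is assumed about $S$, and $\pi$ may be the identity. A
valuation is \emph{horizontal} if it is trivial on $\C(S)$, and
\emph{vertical} otherwise.

Write $\dv\omega+m\Delta=\pi^*L$ with a rational pluricanonical form
$\omega$. This formula defines a crepant pair on every normal
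birational model of $Y$ projective over $S$. Hence, without changing
$\V$, we may blow up $S$, replace the generic fiber by a crepant
birational effective pair, or enlarge the base using a contraction of
the generic fiber.

Call $f\in\C(Y)^*$ \emph{regular} if on the generic fiber it has poles
only along $\red$. This property survives the above operations as long
as only places are extracted on the generic fiber. A function on $\V$
is \emph{admissible} if it has the form $c\,v(f)$ with $f$ regular and
$c\in\Q_{>0}$. Sums of admissible functions are admissible. So are
minima, since $\min(v(f),v(f'))=v(f+\lambda f')$ on $\V$ for general
$\lambda\in\C$.

Besides the standard minimal model program (MMP) \cite{BCHM} and
inversion of adjunction \cite{Kollar}, we use three results.

\smallskip
(A) \emph{Connectedness} (\cite[Theorem 1.1]{FS}, with
\cite[Theorem 5.48]{KM}). Let $Y\to S$ be a projective contraction,
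$B\ge0$, $K_Y+B\sim_{\Q,S}0$, and let $\eta\in S$ be a scheme point.
Suppose that $(Y,B)$ is not lc at some point over $\eta$. Then on any
log resolution the union of the components of coefficient $\ge1$ has
connected fiber over $\eta$.

(B) \emph{Purity} (\cite[Theorem 4.40]{Kollar}). In an effective dlt
CY fibration, the centers which are minimal among those meeting a given
fiber have the same dimension. Thus the dual complex of an effective
CY fibration over a local base is pure dimensional.

(C) \emph{Ample boundaries} (\cite{KX}, in the form of
\cite[Theorem 1.7]{MM}). Over an algebraically closed field of
characteristic $0$, an effective projective pair with
$K+\Delta\sim_\Q0$ has a dlt crepant birational model with a
contraction to a variety $Z$ such that every center dominates $Z$ and
$\red$ is the support of an effective divisor ample over $Z$.

\begin{lemma}\label{L:model}
Suppose that a place $E$ of a CY fibration dominates a prime divisor
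$P\subset S$. Then over a neighborhood of the generic point of $P$ there
is an effective dlt crepant model containing $E$, on which
$\pi^{-1}(P)\subset\red$. On the generic fiber it extracts only places.
\end{lemma}
\begin{proof}
We shrink $S$ freely around the generic point of $P$. Take a log
resolution $(Y',\Delta')$ of $\Delta$ and $\pi^{-1}(P)$ containing $E$.
Obtain $\Theta$ from $\Delta'$ by raising to $1$ the coefficients of all
exceptional divisors and all divisors over $P$. Then
$K_{Y'}+\Theta\sim_{\Q,S}G$, where $G=\Theta-\Delta'\ge0$. The generic
fiber has a good minimal model, and all centers of
$\Theta-\varepsilon\pi^*P$ are horizontal. By \cite[Theorem 1.1]{HX} an
MMP with scaling ends with a good minimal model over $S$. It contracts
only components of $G$, so it does not contract $E$.

On this model $G$ is semiample over $S$ and has Iitaka dimension $0$ on
the generic fiber. Hence it is a multiple of $\pi^*P$. It does not
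contain $E$, so $G=0$.
\end{proof}

\section{A regular function cuts the dual complex into two cones}
\begin{theorem}\label{T:cones}
Let $\varphi$ be an admissible function for a CY fibration. If
$\varphi$ is positive at some horizontal valuation, then the
subpolyhedra $\{\varphi\ge0\}$ and $\{\varphi\le0\}$ of $\Gamma$ are both
PL cones over $\{\varphi=0\}$.
\end{theorem}

When $S$ is a point, collapsibility statements of this kind were
obtained by Filipazzi and Svaldi \cite{FS} and by Mauri and Moraga
\cite{MM}. The use of Mori fiber spaces goes back to \cite{dFKX} and
\cite{KX}. The Morse theory is modeled on the soul theorems of
Cheeger--Gromoll and Perelman, with admissible functions in the role of
concave ones.

We recall some PL topology \cite{RS}. A locally collared subpolyhedron
is collared. Call a level $\{h=c\}$ of a rational PL function $h$ on
$\Gamma$ \emph{bicollared} if it is collared in $\{h\ge c\}$ and in
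$\{h\le c\}$. For rational $c$ it is enough to check this near rational
points. It holds near a point if both halves of the link are cones over
their common part.

\smallskip
(P) \emph{If $a<b$ are rational and all rational levels in $[a,b]$ are
bicollared, then $\{a\le h\le b\}$ is a product with ends $\{h=a\}$ and
$\{h=b\}$.}
\smallskip

Indeed, $h$ is a product over any interval containing no value at a
vertex. For such a value $c$ and small $\varepsilon$, the sets
$h^{-1}[c,c+\varepsilon]$ and $h^{-1}[c-\varepsilon,c]$ are regular
neighborhoods of the level in its two sides. By uniqueness of regular
neighborhoods they are collars.

\begin{lemma}\label{L:max}
Let $\pi$ be an effective CY fibration, and let $f$ have poles on $Y$ only
along $\red$. Let $E$ be a place with $\ord_Ef=0$, and let $\eta$ be the
generic point of its image in $S$. Suppose that $v(f)>0$ for some
$v\in\V$ whose center on $S$ contains $\eta$. Then $f|_E$ has positive
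value at some point of $\Gamma(E,\Delta_E)$ lying over $\eta$.
\end{lemma}
\begin{proof}
We may replace $S$ by its strict henselization at $\eta$. All the data
come from an \'etale neighborhood, so (A) remains available. Put
$\varphi(v)=v(f)$. We prove by induction on $\dim\Gamma$ that, over a
strictly local base, if $\varphi$ is positive somewhere, then it takes
positive values near each of its zeros. At a place lying over $E$ this
gives the lemma.

Choose a log resolution of $\Delta$ and $\dv f$ on which $f$ is a
morphism to $\mathbb{P}^1$. Then $\varphi$ is linear and does not change
sign on any simplex. For small $\varepsilon>0$ the divisor
$\Delta+\varepsilon\dv f$ is effective and not lc. Its components of
coefficient $\ge1$ on the resolution are the vertices with $\varphi\ge0$.
By (A) the subcomplex $\{\varphi\ge0\}$ is connected.

Let $G$ be the set of zeros of $\varphi$ near which $\varphi\le0$. It is a
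union of open simplices and a proper open subset of $\{\varphi\ge0\}$. If
it is not empty, its closure contains a place $E'\notin G$. Realize $E'$
on a dlt modification. The Stein factorization of $E'\to S$ is an
effective CY fibration over a strictly local base, and $f|_{E'}$ has
poles only along $\lfloor\Delta_{E'}\rfloor$. The function defined by
$f|_{E'}$ is positive somewhere, since $E'\notin G$. It also has a zero
near which it is nonpositive, since $E'\in\overline G$. This contradicts
the inductive hypothesis.
\end{proof}

We prove Theorem~\ref{T:cones} by induction on $\dim Y$, together with
the next lemma. The lemma uses the theorem only in smaller dimensions.

\begin{lemma}\label{L:bicollar}
\textup{(a)} In the situation of Lemma~\ref{L:max} the zero set of
$v(f)$ is bicollared near $E$.

\textup{(b)} Let $\varphi$ be admissible for a CY fibration, and let $E$
be a place with $\varphi(E)=0$. Suppose that $\varphi(v)>0$ for some $v$
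whose restriction to $\C(S)$ is a nonnegative multiple of the restriction
of $\ord_E$. Then $\{\varphi=0\}$ is bicollared near $E$.
\end{lemma}
\begin{proof}
(a) Realize $E$ on a dlt modification. Then the Stein factorization of
$E\to S$ is a CY fibration and $f|_E$ is regular. By Lemma~\ref{L:max},
$f|_E$ has positive value at a horizontal valuation. Thus
Theorem~\ref{T:cones} applies to the link of $E$.

(b) Let $\varphi=c\,v(f)$. If $E$ is vertical, blow up $S$ so that $E$
dominates a divisor. In either case there is a neighborhood of the
generic point of the image of $E$ over which a crepant model satisfies
the assumptions of Lemma~\ref{L:max}. For horizontal $E$ this is clear,
and for vertical $E$ it follows from Lemma~\ref{L:model}. The properties
of $E$ and $f|_E$ verified in (a) concern only the generic fiber of $E$
over its image, and $K_E+\Delta_E$ is $\Q$-trivial over the whole image.
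So Theorem~\ref{T:cones} again applies to the whole link.
\end{proof}

Say that a CY fibration with generic fiber $F$ has \emph{affine type} if
$F\setminus\red$ is affine and meets no center.

\begin{lemma}\label{L:rho}
For a fibration of affine type, let $\varphi$ be a homogeneous rational
PL function which is positive somewhere. Then there is a function
$\rho>0$ on $\V\setminus\{0\}$ such that $-\rho$ is admissible and
$\varphi/\rho$ attains its maximum on $\Gamma$ at a single point $e$. If
$\varphi$ is positive at a horizontal valuation, then $e$ can be taken
horizontal.
\end{lemma}
\begin{proof}
Every nonzero $v\in\V$ is negative on some regular function. For vertical
$v$ take an element of $\C(S)$. For horizontal $v$ use that its center
lies outside the affine variety $F\setminus\red$. By compactness there
are regular $f_1,\dots,f_m$ with $\min_iv(f_i)<0$ for all $v\ne0$.
Finitely many rational functions separate the points of $\V$, and each
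is a ratio of regular ones. So we may assume that
$v\mapsto(v(f_i))_i$ is injective.

Choose $g\in\C(S)^*$ which is defined at the generic points of the images
of all strata of a log resolution and vanishes on those images that are
different from $S$. Then $v(g)\ge0$ on $\V$, with equality exactly for
horizontal $v$. Put
$$\rho(v)=-\min_iv(f_i)-\sum_i\varepsilon_iv(f_i)+Nv(g)$$
with small rational $\varepsilon_i>0$. Triangulate $\Gamma$ so that
$\varphi$ and all the terms of $\rho$ are linear on simplices. The maximum
set of $\varphi/\rho$ is the subcomplex spanned by the maximizing vertices.
If $\varphi$ is positive at a horizontal valuation and $N$ is large, these
vertices are horizontal. For general $\varepsilon_i$ there is only one of
them, because vertices normalized by $\varphi=1$ are separated by the
$v(f_i)$.
\end{proof}

Note that for $t$ slightly less than the maximum, $\{\varphi\ge t\rho\}$
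is a cone with apex $e$ over $\{\varphi=t\rho\}$.

\begin{proof}[Proof of Theorem~\ref{T:cones}]
Choose a horizontal place $E$ with $\varphi(E)>0$ and a $\Q$-factorial dlt
modification of the generic fiber containing it. The divisor
$K+\Delta-E\sim_\Q-E$ is not pseudoeffective. So its MMP ends with a Mori
fiber space on which $E$ is relatively ample. Take the base of this fiber
space as the new base. Now the generic fiber $F$ is $\Q$-factorial of
Picard number one, $(F,\Delta-E)$ is dlt, and $E$ is still horizontal. In
particular the fibration has affine type.

1) \emph{The positive side.} Take $\rho$ and a horizontal $e$ from
Lemma~\ref{L:rho}. For rational $t$ with $0\le t<\max\varphi/\rho$, the
function $\varphi-t\rho$ is admissible and positive at $e$. By
Lemma~\ref{L:bicollar}(b) its zero set is bicollared. Applying (P) to
$\varphi$ on $\{\rho=1\}$, we see that $\{\varphi\ge0\}$ is the union of a
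small cone at $e$ and a product. Hence it is a cone over
$\{\varphi=0\}$. This argument applies to every admissible function
which is positive at a horizontal valuation.

2) \emph{The negative side.} The function $f$ defining $\varphi$ vanishes
along $E$ on $F$, so it has a pole along another component
$E'\subset\red$. Since the Picard number is one, there is a function $u$
with $\dv u=aE-bE'$ on $F$, where $a,b>0$. Both $u$ and $1/u$ are regular.
By 1) applied to $v(1/u)$, the set $\{v(u)\le0\}$ is a cone over
$\{v(u)=0\}$.

Put $\psi=\min(\varphi,v(u))-\delta\rho$, with rational $\delta>0$ so small
that $\psi(E)>0$. Let $\chi$ be either $\varphi$ or $v(u)$, and identify
$\Gamma$ with $\{\chi-\psi=1\}$. For rational $c\in[0,1]$ the level
$\{\chi=c\}$ is the zero set of $(1-c)\chi+c\psi$. This function is
admissible and positive at $E$, so the level is bicollared. By (P) the set
$\{\psi\le0\}=\{\chi\le1\}$ is obtained from $\{\chi\le0\}$ by attaching a
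product along the collared subset $\{\chi=0\}$. Therefore
$$(\{\chi\le0\},\{\chi=0\})\cong(\{\psi\le0\},\{\psi=0\}).$$
Comparing the two choices of $\chi$, we conclude that $\{\varphi\le0\}$ is
a cone over $\{\varphi=0\}$.
\end{proof}

\section{Singularities and log Calabi--Yau pairs}
We compare two complexes by placing them at the two ends of the dual
complex of a total space. For a subpolyhedron $Q\subset\Gamma$ let $L(Q)$
be the frontier of its regular neighborhood. If $Q$ is a point, $L(Q)$ is
its link. If $Q$ is collared, then $L(Q)\cong Q$.

\begin{proposition}\label{P:product}
Let $\pi\colon(Y,\Delta)\to S$ be an effective CY fibration, and let
$g,h\in\mathcal{O}(Y)$ be nonzero functions such that $h$ vanishes only
along $\red$ and $v(g)+v(h)>0$ on $\Gamma$. Suppose that for every center
$W\subset\{g=h=0\}$ there is a place with $v(h)=0$ whose image in $S$
contains $\pi(W)$. Then
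$$L(\{v(g)=0\})\cong L(\{v(h)=0\}).$$
\end{proposition}
\begin{proof}
Consider $v(g)$ on the slice $\{v(g)+v(h)=1\}$. Its rational levels in
$(0,1)$ are the zero sets of $v(g^a/h^b)$ with $a,b>0$. A place in such a
level has its center in $\{g=h=0\}$, and $v(g^a/h^b)$ is positive at the
place given by the assumption. By Lemma~\ref{L:bicollar}(a) these levels
are bicollared. By (P) the levels $\varepsilon$ and $1-\varepsilon$ are PL
homeomorphic, and they are the two frontiers.
\end{proof}

Let $(C,0)$ be a curve germ with parameter $s$. Call a CY fibration over
it \emph{split} if it has a place over $0$ and admits a log resolution with
the following properties: the fiber over $0$ is reduced, it has simple
normal crossings with the boundary, and all horizontal centers have
geometrically irreducible generic fibers. By semistable reduction, any CY
fibration with a place over $0$ becomes split after a finite base change,
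the boundary being pulled back crepantly. Further base changes do not
change $\Gamma$, because the pullback of such a resolution is toroidal
with the same strata.

\begin{proposition}\label{P:collar}
Let $(Y,\Delta)$ be a pair, let $s\in\mathcal{O}(Y)$ be nonzero, and put
$Q=\{v(s)=0\}\subset\Gamma$. Suppose that $Q$ is pure dimensional and
$\dim\Gamma\le\dim Q+1$.

\textup{(a)} If, in the triangulation given by some toroidal model, every
vertex of $Q$ is crepant birational to a split CY fibration with parameter
$s$, then $Q$ is collared.

\textup{(b)} If $(Y,\Delta)$ is itself a split CY fibration with parameter
$s$, then $\Gamma$ is a cone over $Q$.
\end{proposition}
\begin{proof}
We use induction on $\dim Y$.

(a) The link in $\Gamma$ of a vertex of $Q$ has dimension at most $\dim Q$.
Its link in $Q$ is pure of dimension $\dim Q-1$. By (b) in smaller
dimension, the first link is a cone over the second. So $Q$ is collared in
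the open stars of its vertices, and these cover $Q$.

(b) On the model of Lemma~\ref{L:model} the special fiber is connected,
lies in $\red$, and meets every horizontal center. Hence
$\Sigma=\{v\in\V:v(s)=1\}$ is connected and dense in $\Gamma$. If $Q$ is
empty, it follows that $\Gamma$ is a point. Otherwise the horizontal places
on a split resolution are again split CY fibrations, so $Q$ is collared
by (a).

Apply (C) to the geometric generic fiber. After a base change we get a
factorization $Y\to S\to C$ of a crepant model, in which $Y\to S$ is a CY
fibration of affine type and all points of $Q$ are horizontal over $S$.

We claim that all $v\in\Sigma$ have the same restriction to $\C(S)$.
Suppose not. Then $v(g)$ is nonconstant on $\Sigma$ for some $g\in\C(S)$.
Subdivide $\Sigma$ so that $v(g)$ is affine on the cells. By connectedness
it is nonconstant on some maximal cell. Let $w$ be a rational interior
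point of this cell and let $\nu$ be its restriction to $\C(S)$, a
divisorial valuation. Let $\Gamma_\nu\subset\Gamma$ consist of the points
restricting to nonnegative multiples of $\nu$. Near $w$ this set lies in a
level of $v(g)$ on $\Sigma$, so its dimension at $w$ is at most $\dim Q$. On
the other hand, by Lemma~\ref{L:model} it is the dual complex of an
effective CY fibration over the valuation ring of $\nu$, whose special
fiber lies in the reduced boundary. It contains $Q$ in the closure of its
vertical part, and it is pure by (B). So its dimension is at least
$\dim Q+1$ everywhere. This contradiction proves the claim.

Apply Lemma~\ref{L:rho} to the admissible function $\varphi=v(s)$. For
rational $t$ with $0<t<\max\varphi/\rho$, the point $e$ and all zeros of
$\varphi-t\rho$ lie in $\Gamma\setminus Q$. By the claim and
Lemma~\ref{L:bicollar}(b) these zero sets are bicollared. By (P) the set
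$\{\varphi\ge t\rho\}$ is a cone over its frontier. For small $t$ the set
$\{\varphi\le t\rho\}$ is a regular neighborhood of $Q$, hence a collar.
\end{proof}

In Theorems~\ref{T:sing} and~\ref{T:pairs} it is enough to compare a given
fiber $X_0$ with a general one. We may shrink $C$ and make finite base
changes. Let $s$ be a parameter at $0$.

\begin{proof}[Proof of Theorem~\ref{T:sing}]
We may assume that the complexes are nonempty and that $X$ is affine. By
inversion of adjunction $(X,X_0)$ is lc, and it is plt outside the section.
Its centers are $X_0$, the section, and $x_0$. In $\Gamma=\Gamma(X,X_0)$ the
link of the vertex $X_0$ is $\Gamma(X_0)$. The places in $Q=\{v(s)=0\}$ are
those centered on the section. Choose a function $g$ which vanishes on the
section but not identically on $X_0$. Then $\{v(g)=0\}$ is the vertex $X_0$.
Proposition~\ref{P:product}, with $\pi$ the identity and $h=s$, gives
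$\Gamma(X_0)\cong L(Q)$.

Realize a place of $Q$ on a dlt modification. It is then a CY fibration
over the section. It meets the divisor of $s$, which lies in the reduced
boundary, so it has a place over $0$. Fix a log resolution. Its normalized
base changes are toroidal. After a suitable base change all vertices of $Q$
are split, and $Q\cong\Gamma(X_c)$ for general $c$. By (B) both $Q$ and
$\Gamma$ are pure, so
$$\dim\Gamma=\dim\Gamma(X_0)+1=\dim Q+1.$$
By Proposition~\ref{P:collar}(a) we have $L(Q)\cong Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:smoothing}]
Given two germs $\gamma$ and $\gamma'$, take \'etale coordinates centered at
$p$ and pull the family back by the map $(s,t)\mapsto\gamma(t)+\gamma'(s)$,
defined on an \'etale neighborhood of the origin. Call the result $Z$. It
contains $X=\{s=0\}$ and $X'=\{t=0\}$, which are \'etale neighborhoods of
$X_0$ in $Y_\gamma$ and $Y_{\gamma'}$. We work near $X_0$.

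By inversion of adjunction $(X,X_0)$, $(X',X_0)$ and $(Z,X+X')$ are lc.
Since $X$ and $X'$ are klt outside $X_0$, they are klt. So $(Z,X)$ and
$(Z,X')$ are plt. Therefore in $\Gamma(Z,X+X')$ the sets $\{v(t)=0\}$ and
$\{v(s)=0\}$ are the vertices $X$ and $X'$. Their links are $\Gamma(X,X_0)$
and $\Gamma(X',X_0)$. Now apply Proposition~\ref{P:product} with $\pi$ the
identity, $g=t$ and $h=s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:pairs}]
The pair $(X,D+B+X_0)$ is lc, and $(X,B+X_0)$ is plt. Pass to an affine open
subset which contains the generic points of all centers and on which a
multiple of $D$ has an equation $g$. This does not change $\Gamma$. The set
$\{v(g)=0\}$ is the vertex $X_0$, and every center in $D\cap X_0$ lies on a
horizontal component of $D$. By Proposition~\ref{P:product},
$\Gamma(X_0,D_0+B_0)\cong L(Q)$, where $Q=\{v(s)=0\}$.

After a base change, $X\to C$ is split and $Q$ is the dual complex of a
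general fiber. By (B) and the assumption, $\dim\Gamma=\dim Q+1$. By
Proposition~\ref{P:collar}(b) we have $L(Q)\cong Q$.
\end{proof}

Looijenga \cite{Looijenga} showed that a smoothable surface cusp gives rise
to an anticanonical cycle on a rational surface.
Proposition~\ref{P:product} yields a topological analog in every dimension.

\begin{corollary*}
Let $(X_0,x)$ be an isolated lc singularity which is not klt and has a
$\Q$-Gorenstein smoothing. Then $\Gamma(X_0)$ is PL homeomorphic to the dual
complex of a log Calabi--Yau pair on a variety of Fano type of the same
dimension as $X_0$.
\end{corollary*}
\begin{proof}
The total space $X$ of the smoothing is klt, and $x$ is a center of the lc
pair $(X,X_0)$. For small $\varepsilon>0$, the threshold of the maximal ideal
of $x$ with respect to $(X,(1-\varepsilon)X_0)$ is computed only by places of
$(X,X_0)$. Tie breaking, as in \cite[Lemma 1]{Xu}, gives a plt blowup $Y\to X$
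extracting one of these places, say $E$. Then $E$ is of Fano type and
$(E,\Delta_E)$ is log Calabi--Yau.

On an affine open subset of $Y$ meeting all centers, let $g$ and $h$ be
equations of multiples of the proper transform of $X_0$ and of $E$. Then
$\{v(g)=0\}$ is the vertex $E$ and $\{v(h)=0\}$ is the vertex $X_0$. By
Proposition~\ref{P:product} their links are PL homeomorphic.
\end{proof}

\section{Calabi--Yau degenerations}
We turn to Theorem~\ref{T:skeleton}. Let $n$ be the dimension of the fibers.
The dimension of $\Sk(\gamma)$ is the exponent of $|\log|t||$ in the growth
of the volume of a holomorphic $n$-form \cite{BJ}. By Schmid's norm estimates
\cite{Schmid}, this is the number $k$ such that $F^n$ has weight $n+k$ in the
limit mixed Hodge structure. The weight filtration is the same for all
interior elements of the monodromy cone \cite{CK}, and the limit Hodge numbers
are constant along an open stratum of $B$. So $\dim\Sk(\gamma)$ depends only
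on the open stratum containing $\gamma(0)$.

\begin{lemma}\label{L:surface}
Let $S$ be a surface germ with coordinates $s,t$, and let the family be smooth
over $\{st\ne0\}$. Let $A_t$ be the skeleton of a general arc $\{s=c\}$ ending
on $\{t=0\}$, and define $A_s$ symmetrically. Let $k$ be the dimension of the
skeleta of arcs at the origin.

\textup{(a)} If the family is smooth over $\{t\ne0\}$, then the skeleton of the
arc $\{s=0\}$ is PL homeomorphic to $A_t$.

\textup{(b)} If $\dim A_s=\dim A_t=k$, then $A_s\cong A_t$.
\end{lemma}
\begin{proof}
We may extract roots of $s$ and $t$ and pass to \'etale neighborhoods of the
origin. So assume that the monodromy is unipotent and that the family has a
smooth projective extension $Y\to S$ which is semistable over the generic
points of the axes. We may take the reduced preimage $\Theta$ of the axes to
have simple normal crossings. In case (a) we keep the given family over
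$\{t\ne0\}$.

Let $\Omega$ generate the line bundle $F^n$ in the canonical extension, and put
$$\omega=\Omega\wedge\frac{ds}{s}\wedge\frac{dt}{t},\qquad
\Delta=-\dv\omega.$$
Along a divisor $P$ on any blowup of $S$, the norm of $\Omega$ and its inverse
grow at most logarithmically \cite{Schmid}. Testing square integrability, we
find that $\omega$ has at most simple poles along divisors over $P$, and that a
pole occurs exactly when $ds\wedge dt/st$ has a pole along $P$. Thus
$(Y,\Delta)$ is a pair, it has places over both axes, and every place restricts
to a monomial valuation in $s,t$.

The divisor $G=\Theta-\Delta$ is effective and vertical, and over each axis it
omits a component. Thus it is very exceptional, and by
\cite[Theorem 1.8]{Birkar} an MMP for $K_Y+\Theta\sim G$ over $S$ contracts it.
We obtain an effective dlt crepant model whose boundary is the reduced preimage
of the axes. Put $Q_t=\{v(s)=0\}$ and $Q_s=\{v(t)=0\}$.
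Proposition~\ref{P:product} gives
$$L(Q_s)\cong L(Q_t).$$

On the effective model, every center over one axis meets the boundary over the
other. Hence each maximal simplex of $\Gamma$ has a rational interior point $w$
with $w(s),w(t)>0$. The points of this simplex with the same ratio $v(s)/v(t)$
form a subset of codimension at most one, and they lie over a single divisor $P$
above the origin. Restricting a log resolution to a general arc transversal to
$P$, we see that this subset has dimension at most $k$. So $\dim\Gamma\le k+1$.

Each vertex of $Q_t$ is a CY fibration over $\{t=0\}$ with a place over the
origin, and similarly for $Q_s$. Extract further roots of $s$ and $t$ and pass to
an \'etale neighborhood. The normalized pullback of $Y$ is toroidal. Since the
vertices had multiplicity one, the new vertices of $Q_t$ and $Q_s$ are birational
to the components of the base changes of the old ones along the axes. So we can
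make all of them split, and make the strata over the axes geometrically
irreducible. Then $Q_t\cong A_t$ and $Q_s\cong A_s$. Both are pure by (B). By
Proposition~\ref{P:collar}(a), each is collared if its dimension is $k$. This
proves (b).

In case (a), all points of $\{t=0\}$ lie in one open stratum, so $\dim A_t=k$
and $L(Q_t)\cong A_t$. The set $Q_s$ is the single vertex given by the family over
$\{s=0\}$. Its link is the locus where $\Omega\wedge dt/t$ has log discrepancy $0$
on that family. The root of $t$ being sufficiently divisible, this is the skeleton
of the arc $\{s=0\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:skeleton}]
Choose \'etale coordinates $x_1,\dots,x_m$ at $p$ with $B=\{x_1\cdots x_r=0\}$.
An arc at $p$ has the form $x_i=t^{a_i}u_i(t)$ for $i\le r$ and $x_j=t\,u_j(t)$
for $j>r$, where $a_i>0$ and $u_i(0)\ne0$. Interpolate linearly between these
functions and $u_i=1$, $u_j=0$, omitting the finitely many values of the parameter
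at which some $u_i(0)$ vanishes. By Lemma~\ref{L:surface}(a), every arc of this
family has the same skeleton as a general one. So the skeleton depends only on $p$
and $a=(a_1,\dots,a_r)$. Moving $p$ along curves in its open stratum, we see in the
same way that it is locally constant along the stratum.

Now pull the family back by $x_i=s^{a_i}t^{b_i}$, $x_j=0$, where $b_i\ge0$. If all
$b_i$ are positive, both axes map to $p$, and Lemma~\ref{L:surface}(b) shows that
$a$ and $b$ give the same skeleton. Hence the skeleton depends only on the open
stratum of $p$.

By setting some of the $b_i$ equal to zero, we can map a general point of $\{t=0\}$
into any given stratum whose closure contains $p$. By Lemma~\ref{L:surface}(b),
two incident strata with skeleta of equal dimension have PL homeomorphic skeleta.
Finally, the strata which meet a connected set are joined to each other by chains
of incidences among themselves.
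\end{proof}

\section{Some remarks}
The assumption on the dimension cannot be dropped. In the family
$$\{xyz+x^4+y^4+z^4+c(x^3+y^3+z^3)=0\}\subset\C^3$$
the singularity at $c=0$ is the cusp considered in \cite{Stepanov}, and its dual
complex is a circle. For small $c\ne0$ the singularity is simple elliptic, and its
dual complex is a point. The klt assumption in Theorem~\ref{T:pairs} is also needed.
The pair $(\mathbb{P}^1,\infty+\frac12[c]+\frac12[-c])$ has one place for $c\ne0$
and two places for $c=0$.

Theorem~\ref{T:smoothing} requires no Calabi--Yau condition. It shows that the dual
complex of a smoothing of a semi-log canonical hypersurface or complete intersection
inside its ambient space is an invariant of the singular fiber, however singular the
total space may be. For instance, any one-parameter family of smooth hypersurfaces of
degree $n+2$ in $\mathbb{P}^{n+1}$ tending to the union of the coordinate hyperplanes
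has a PL $n$-sphere as its skeleton, because this is true for a general pencil.

Our results do not settle the questions of \cite{KX}: whether the dual complex of a log
Calabi--Yau pair is a finite quotient of a sphere, and whether the skeleton of a maximal
degeneration of strict Calabi--Yau manifolds is a sphere. They show that it is enough to
answer these questions for one member of each family in Theorem~\ref{T:pairs}, and for one
arc at each connected component of the maximal locus in Theorem~\ref{T:skeleton}.

Nor does Theorem~\ref{T:sing} cover singularities worse than log canonical.
Proposition~\ref{P:product} applies to arbitrary lc pairs, but
Proposition~\ref{P:collar} uses that the strata are log Calabi--Yau. Is the PL type of the
minimal dual complex of \cite{dFKX} constant in every family of isolated hypersurface
singularities with constant Milnor number?

\end{document}
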